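# Semidefinite programming with stale factorizations: breaking the $n^{\omega+1/2}$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Interior point methods solve the MaxCut semidefinite program to high accuracy in about $\sqrt n$ iterations, each of which inverts an $n\times n$ matrix. To our knowledge, the resulting bound $n^{\omega+1/2}$ has been improved only through improvements to the matrix multiplication exponent $\omega$. We give a randomized algorithm with exponent
$$\omega+\tfrac12-\tfrac12\min\{\omega-2,\alpha\},$$
where $\alpha>0.32$ is the dual exponent of matrix multiplication. This is a polynomial improvement whenever $\omega>2$, and it equals $(\omega+3)/2$ when $\omega\le2.32$. The bound holds for every SDP whose constraint matrices have $O(n)$ nonzero entries in total or, more generally, total rank $O(n)$. It follows from a trade-off valid for all SDPs: for any $1\le h\le n$, about $\sqrt{n/h}$ Hessian factorizations and $\sqrt{nh}$ steps of rank $h$ suffice.

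## 1. Introduction

Consider the primal–dual pair
$$\min\{\langle C,X\rangle:\ \mathcal A(X)=b,\ X\succeq0\},\qquad \max\{b^\top y:\ S=C-\mathcal A^*(y)\succeq0\}.$$
Here $\mathcal A(X)=(\langle A_i,X\rangle)_{i\le m}$, the $A_i$ are linearly independent symmetric $n\times n$ matrices, and $n\ge2$.

We write $\|\cdot\|$ for the Frobenius norm and $\|\cdot\|_{\rm op}$ for the operator norm. Time means the number of real arithmetic operations, including square roots and Gaussian samples. The notation $O^*$ hides factors $n^{o(1)}\operatorname{polylog}(1/\varepsilon)$.

Let $\mathrm{MM}(n,r)$ be the cost of a matrix product with dimensions $n,n,r$ in any order, and write $\mathrm{MM}(n,n^\kappa)=n^{\omega(\kappa)+o(1)}$. The function $\omega(\kappa)$ is convex, $\omega(1)=\omega$, and $\omega(\kappa)=2$ for $\kappa\le\alpha$, where $\alpha>0.32$ [19].

### 1.1 The problem and previous results

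The constraints have **total rank $q$** if the $A_i$ are given as sums of matrices $\pm uu^\top$, with at most $q$ terms altogether. Constraints with $q$ nonzero entries in total have total rank $q$. The cost matrix $C$ is arbitrary. The case $q=O(n)$ includes:

- the MaxCut and Grothendieck relaxations;
- the Lovász theta function of graphs with $O(n)$ edges;
- SDPs with $O(n)$ rank-one measurements.

The best known high-accuracy bounds are as follows.

| Method | Time, up to $O^*$ | At $m,q=\Theta(n)$ |
|---|---|---|
| Classical path following [1, 16], using low-rank structure [3] | $\sqrt n\,(q^\omega+n^\omega)$ | $n^{\omega+1/2}$ |
| Cutting planes [10] | $m(\mathrm{nnz}+m^2+n^\omega)$ | $n^{\omega+1}$ |
| Jiang, Kathuria, Lee, Padmanabhan, Song [11] | $\sqrt n\,(mn^2+m^\omega+n^\omega)$ | $n^{3.5}$ |
| Huang, Jiang, Song, Tao, Zhang [9] | $\sqrt n\,(m^2+n^4)+m^\omega+n^{2\omega}$ | at least $n^{4.5}$ |
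| Jiang, Natura, Weinstein [12], for the rank-one structure of sums of squares | $\sqrt n\,(q^2+q^{\omega-1/2}n^{1/2})$ | $n^{\omega+1/2}$ |

Barriers of volumetric or Lee–Sidford type [16, 21] aim to reduce the iteration count when $m\ll n$, which is a different regime.

The authors of [11] list the per-iteration costs $m^\omega$ and $n^\omega$, for inverting the Hessian and the slack matrix, among the "natural barriers" to faster interior point methods. For linear programs, such costs can be amortized by low-rank updates [5]. For SDPs, a rank-one change of the slack matrix can change the Hessian by rank $n$. Accordingly, the gains of [9, 12] require many more than $n$ constraints. This leaves the following question.

> Can the MaxCut SDP, and sparse SDPs of the same size, be solved to high accuracy polynomially faster than $\sqrt n$ matrix multiplications?

We show that the answer is yes whenever $\omega>2$.

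### 1.2 Results

Call an SDP **normalized** if $X=I$ is feasible and $I\in\operatorname{span}\{A_i\}$. The MaxCut SDP is normalized. Proposition 3 below removes this assumption.

The constraints enter the running time through two costs:

- $c_H$ is the cost of forming the Hessian $H_{ij}=\operatorname{tr}(A_iWA_jW)$ from $W$.
- $c_A(r)$ is the cost of computing $\mathcal A(U_1U_2^\top)$ and $\mathcal A^*(y)U_1$ for $U_1,U_2\in\mathbb R^{n\times r}$. Always $c_A(r)=O(\mathrm{nnz}+\mathrm{MM}(n,r))$.

**Theorem 1 (trade-off).** Let the SDP be normalized, let $1\le h\le n$ be an integer, and let $0<\varepsilon<1/2$. A randomized algorithm returns, with probability at least $1-\varepsilon$, feasible $X,S\succ0$ with duality gap $\langle X,S\rangle\le\varepsilon\|C\|$. It forms and inverts $O(\sqrt{n/h}\,\log n\,\log(n/\varepsilon))$ Hessians, and its running time is
$$O^*\Big(\sqrt{n/h}\,\big(c_H+c_A(n)+m^\omega+n^\omega\big)+\sqrt{nh}\,\big(c_A(h)+\mathrm{MM}(n,h)+m^2\big)\Big).$$

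**Theorem 2 (sparse and low-rank constraints).** If the constraints have total rank $q$, with $n\le q\le n^2$, the running time is $O^*(\sqrt n\,q^{e})$, where
$$e=\min_{0\le\kappa\le1/2}\max\Big\{\omega-\frac\kappa2,\ \omega(\kappa)+\frac\kappa2\Big\}\ \le\ \omega-\frac12\min\{\omega-2,\alpha\}.$$

For $q=O(n)$, and in particular for MaxCut, this gives the following bounds.

| Matrix multiplication | Previous bound | This paper |
|---|---|---|
| Schoolbook | $n^{3.5}$ | $n^{3.25}$ |
| Bounds of Alman et al. [2] | $n^{2.872}$ | $n^{2.689}$ |
| $\omega\le2.25$, the recent bound quoted in [21] | $n^{2.75}$ | $n^{2.625}$ |

Only the last row uses $\omega\le2.25$.

**Proposition 3 (general starting point).** Suppose that the SDP, not necessarily normalized, has an optimal solution of trace at most a given $\rho>0$. Within the time bounds of Theorems 1 and 2, and with probability at least $1-\varepsilon$, one can find $X\succeq0$ with
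$$\langle C,X\rangle\le\mathrm{OPT}+\varepsilon\rho\|C\|,\qquad |\langle A_i,X\rangle-b_i|\le\varepsilon\,|b_i-\rho\operatorname{tr}A_i|\quad\text{for all }i.$$

These are arithmetic bounds, like those we compare with; we do not analyze bit complexity. We do not claim that the new exponent is optimal. We obtain no gain for $m\approx n$ dense unstructured constraints, where reading the input dominates each iteration.

### 1.3 Approach and credit

The idea of reusing a factorization comes from Chayti and Jaggi [4], who build on lazy Hessians [7]. They keep taking steps with an old factorization, let its **age** set the regularization, and pay an average over ages rather than the worst case; our damping and rank averaging resemble these last two features. Their estimates require a globally Lipschitz Hessian, which the log-determinant barrier lacks, so we need different ones.

We use one factorization for $O(h)$ steps of a fixed-point iteration, damped according to the age $j$. Three facts make this work.

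1. A constant fixed-point residual already gives a direction that decreases a centrality potential by a constant *factor* (Lemmas 6 and 10).
2. The iteration depends only on eigenvalues outside $[-2,2]$. At age $j$ there are only $O(h+h^2/(j+1))$ of these (Lemma 8).
3. Averaged over ages, this rank is $O(h\log(2h))$. Thin matrix products therefore replace both the Hessian inversion and the slack inversion.

Several ingredients are known. The potential, its behavior along the central path, and the Newton direction $N$ below come from Permenter's geodesic interior point method [17]. Our fixed-point map is of Peaceman–Rachford type [15], and the damping is Halpern's iteration [13, 6]. Lemma 9 is randomized subspace iteration [8] combined with singular value thresholding [18]. Splitting methods have been combined with barriers and with central-path rescaling in [14, 20]. Facts 1–3 and the resulting running times are the new contributions.

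## 2. Scalings and the potential

Until Section 7, the SDP is normalized and $\|C\|=1$. Both problems are strictly feasible: take $X=I$ and $S=C+2I$. Hence for each $\mu>0$ there is a unique feasible pair $X_\mu,S_\mu\succ0$ with $X_\mu S_\mu=\mu I$. These pairs form the central path [16].

The algorithm stores only $\mu$ and an invertible $n\times n$ matrix $F$. For the analysis, define
$$\hat S=\frac{F^\top S_\mu F}{\sqrt\mu},\qquad \hat X=\frac{F^{-1}X_\mu F^{-\top}}{\sqrt\mu}=\hat S^{-1},$$
$$D=\frac{\hat S-\hat X}{2},\qquad G=\frac{\hat S+\hat X}{2}-I,\qquad \Phi=\Phi(F,\mu)=\operatorname{tr}G.$$

Let $\Pi$ be the orthogonal projection, in the space of symmetric matrices, onto $\operatorname{span}\{F^\top A_iF\}$. Put $\Pi^\perp=\mathrm{Id}-\Pi$ and $R=\Pi-\Pi^\perp$. The reflection $R$ is an isometry. With $W=FF^\top$ and $H_{ij}=\operatorname{tr}(A_iWA_jW)$,
$$\Pi Y=F^\top\mathcal A^*\big(H^{-1}\mathcal A(FYF^\top)\big)F.\tag{1}$$

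The matrices $\hat X$ and $\hat S$ are unknown. However, the matrix
$$N=\Pi(I-\hat X)+\Pi^\perp(\hat S-I)$$
is computable, because feasibility gives
$$\Pi\hat X=\frac{F^\top\mathcal A^*(H^{-1}b)F}{\sqrt\mu},\qquad \Pi^\perp\hat S=\frac{\Pi^\perp(F^\top CF)}{\sqrt\mu}.\tag{2}$$

**Lemma 4.**

(a) $G\succeq0$ and $-(I+G)\preceq D\preceq I+G$.

(b) $\|D\|^2=\|G\|^2+2\Phi$, $\ \|G\|\le\Phi$, and $\|D\|\le\Phi+1$.

(c) $\langle K,D\rangle\le\|K\|_{\rm op}\Phi+\|K\|\sqrt{2\Phi}$ for every symmetric $K$.

(d) $D=N+RG$.

*Proof.* The matrices $\hat S,\hat X,D,G$ commute. An eigenvalue $s>0$ of $\hat S$ corresponds to eigenvalues $g=(s+1/s)/2-1\ge0$ of $G$ and $d=(s-1/s)/2$ of $D$. These satisfy $d^2=g^2+2g$, which gives (a) and (b).

Since $|d|\le g+\sqrt{2g}$, we can write $D=D_1+D_2$, where $D_1$ has trace norm at most $\Phi$ and $\|D_2\|^2\le2\Phi$. This gives (c).

Finally, $D-RG=\Pi(D-G)+\Pi^\perp(D+G)=N$. ∎

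Scalar functions act on symmetric matrices through their eigenvalues. If $\varphi$ is 1-Lipschitz, then
$$\|\varphi(A)-\varphi(B)\|\le\|A-B\|.\tag{3}$$
Indeed, in terms of eigenpairs $(a_i,u_i)$ of $A$ and $(b_j,v_j)$ of $B$, the square of the left side is $\sum_{i,j}(\varphi(a_i)-\varphi(b_j))^2\langle u_i,v_j\rangle^2$.

## 3. Descent directions from a fixed-point problem

In Sections 3 and 4, $F$ and $\mu$ are fixed. We seek a matrix $Z$ of bounded operator norm that correlates well with the unknown $D$. The Newton direction $N$ correlates well with $D$, but its operator norm can be large. The next lemma describes how it may be corrected.

**Lemma 5.** For any symmetric $L$, the matrix $Z=N+R|L|-L$ satisfies
$$\langle Z,D\rangle\ge\Phi+\tfrac12\|Z\|^2+\langle Z,L\rangle-\operatorname{tr}|L|.$$

*Proof.* By Lemma 4(d), $Z+L-D=R(|L|-G)$. Take squared norms, and use that $R$ is an isometry and $\|D\|^2-\|G\|^2=2\Phi$. This gives
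$$\langle Z,D\rangle=\Phi+\tfrac12\|Z\|^2+\langle Z,L\rangle+\langle|L|,G\rangle-\langle L,D\rangle.$$
Applying Lemma 4(a) to the positive and negative parts of $L$ gives $\langle L,D\rangle\le\langle|L|,I+G\rangle$. ∎

Define
$$\operatorname{clip}(t)=\max\{-2,\min\{t,2\}\},\qquad \operatorname{soft}(t)=t-\operatorname{clip}(t),$$
$$T(M)=N+R\,|\operatorname{soft}(M)|.$$

**Lemma 6.** For a symmetric $M$, put $K=\operatorname{clip}(M)$, $L=\operatorname{soft}(M)$, $E=T(M)-M$, and $Z=T(M)-L=K+E$.

(a) If $\|E\|\le1$, then
$$\|Z\|_{\rm op}\le3,\qquad \langle Z,D\rangle\ge\Phi+\tfrac12\|Z\|^2.\tag{4}$$

(b) For every $M$,
$$\tfrac14\|K\|^2+\operatorname{tr}|L|\le3\Phi+\langle E,D-M\rangle.\tag{5}$$

*Proof.* We have $\langle K,L\rangle=2\operatorname{tr}|L|$, so Lemma 5 gives
$$\langle Z,D\rangle\ge\Phi+\tfrac12\|Z\|^2+\operatorname{tr}|L|+\langle E,L\rangle.\tag{6}$$
If $\|E\|\le1$, then $|\langle E,L\rangle|\le\operatorname{tr}|L|$ and $\|Z\|_{\rm op}\le2+1$. This proves (a).

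For (b), note that $\frac12\|K+E\|^2+\langle E,L\rangle\ge\frac12\|K\|^2+\langle E,M\rangle$. Hence (6) implies
$$\Phi+\tfrac12\|K\|^2+\operatorname{tr}|L|\le\langle K,D\rangle+\langle E,D-M\rangle.$$
By Lemma 4(c), $\langle K,D\rangle\le2\Phi+\|K\|\sqrt{2\Phi}\le4\Phi+\frac14\|K\|^2$. ∎

**Lemma 7.** The map $T$ is nonexpansive and has a fixed point $\bar M$ with $\|\bar M\|\le1+3\Phi$.

*Proof.* Nonexpansiveness follows from (3). For $\eta>0$, the contraction $T/(1+\eta)$ has a fixed point $M_\eta$. At this point $E=\eta M_\eta$, so $\langle E,D-M_\eta\rangle\le\eta\|D\|^2/4$. By (5),
$$\|M_\eta\|\le\|K\|+\operatorname{tr}|L|\le1+\tfrac14\|K\|^2+\operatorname{tr}|L|\le1+3\Phi+\eta\|D\|^2/4.$$
Any limit point of $M_\eta$ as $\eta\to0$ has the required properties. ∎

## 4. Residual and rank as functions of age

Consider the iteration
$$M_0=0,\qquad M_{j+1}=\frac{j+1}{j+2}\,T(M_j).\tag{7}$$
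All steps use the same $H^{-1}$, so $j$ is the age of the factorization. Put $E_j=T(M_j)-M_j$.

**Lemma 8.** Suppose $\Phi\le h$, where $h\ge1$. For every $j\ge0$,
$$\|M_j\|\le8h,\qquad \|E_j\|\le\frac{8h}{j+1}.$$
Moreover, the number of eigenvalues of $M_j$ outside $[-1,1]$ is at most
$$r_j:=\min\Big\{n,\ \Big\lceil12h+\frac{64h^2}{j+1}\Big\rceil\Big\}.$$

*Proof.* Lemma 7 gives $\|\bar M\|\le4h$. By induction and nonexpansiveness, $\|M_j-\bar M\|\le\|\bar M\|$. Thus $\|M_j\|\le8h$.

The residual bound is Lieder's [13]. We recall its potential-function proof (cf. [6]), because we also need the sign of $\langle E_j,M_j\rangle$. Let
$$\Gamma_j=\tfrac12j(j+1)\|E_j\|^2-(j+1)\langle E_j,M_j\rangle,\qquad \Delta=M_{j+1}-M_j.$$
Nonexpansiveness gives
$$\tfrac12\|E_{j+1}-E_j\|^2+\langle E_{j+1},\Delta\rangle-\langle E_j,\Delta\rangle\le0.$$
By (7),
$$(j+1)\Delta=(j+1)E_j-M_{j+1},\qquad (j+2)\Delta=(j+1)E_j-M_j.$$
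Multiply the inequality by $(j+1)(j+2)$. Substitute the first identity into $\langle E_{j+1},\Delta\rangle$ and the second into $\langle E_j,\Delta\rangle$. The terms $\langle E_{j+1},E_j\rangle$ cancel, leaving $\Gamma_{j+1}\le\Gamma_j$. Since $\Gamma_0=0$,
$$\langle E_j,M_j\rangle\ge\tfrac j2\|E_j\|^2\ge0.\tag{8}$$

Nonexpansiveness between $M_j$ and $\bar M$ gives $\frac12\|E_j\|^2\le\langle E_j,\bar M-M_j\rangle$. Together with (8), this yields $\frac{j+1}2\|E_j\|^2\le\langle E_j,\bar M\rangle$. Hence $\|E_j\|\le8h/(j+1)$.

Now combine (5), (8) and $\|D\|\le h+1\le2h$:
$$\|\operatorname{clip}(M_j)\|^2\le12h+4\|E_j\|\,\|D\|\le12h+\frac{64h^2}{j+1}.$$
Each eigenvalue outside $[-1,1]$ contributes at least 1 to the left side. ∎

The rank bound is of order $h^2$ at the worst age, but its average over the first $8h+1$ ages is $O(h\log(2h))$. We use this in the form
$$\sum_{j=0}^{8h}\lceil r_j/h\rceil\le\sum_{j=0}^{8h}\Big(14+\frac{64h}{j+1}\Big)=O(h\log(2h)).\tag{9}$$

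## 5. Thresholding with thin matrix products

**Lemma 9.** Let $M$ be symmetric with $\|M\|\le\Lambda$, where $\Lambda\ge1$. Suppose at most $r$ of its eigenvalues lie outside $[-3/2,3/2]$, where $1\le r\le n$. Let $0<\delta,p<1/2$.

With probability at least $1-p$, one can compute symmetric matrices $\tilde L,\tilde Y$ satisfying
$$\|\tilde L-\operatorname{soft}(M)\|\le\delta,\qquad \big\|\tilde Y-|\operatorname{soft}(M)|\big\|\le\delta.$$
Both are returned in the form $UBU^\top$, where $U$ has at most $r$ columns. The computation uses $s=O(\log(n\Lambda/(\delta p)))$ products of $M$ with matrices of at most $r$ columns, and $s\,n^{o(1)}\mathrm{MM}(n,r)$ further operations.

*Proof.* Draw a standard Gaussian $\Omega\in\mathbb R^{n\times r}$. Let the columns of $U$ be an orthonormal basis of the range of $M^s\Omega$, and put $P=UU^\top$. Such a basis is found within the stated cost by forming the Gram matrix, selecting a maximal independent set of columns by fast elimination, and applying a Cholesky factorization.

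*Step 1: the subspace captures the large eigenvalues.* Work in an eigenbasis of $M$, ordered by decreasing $|\lambda_i|$. Let $\Omega_1$ be the first $r$ rows of $\Omega$, and $\Omega_2$ the remaining rows.

The norm of each row of $\Omega_1^{-1}$ is the reciprocal of the distance from one column of $\Omega_1$ to the span of the others. This distance is distributed as the absolute value of a standard Gaussian. A union bound therefore gives $\|\Omega_1^{-1}\|\le2r^{3/2}/p$ with probability at least $1-p/2$. By Markov's inequality, $\|\Omega_2\|^2\le2n^2/p$ with probability at least $1-p/2$. On both events, $\|\Omega_2\Omega_1^{-1}\|_{\rm op}\le3n^3/p^2$.

If $|\lambda_i|>2$, then $i\le r$. The vector $\lambda_i^{-s}M^s\Omega\Omega_1^{-1}e_i$ lies in the range of $P$, and its distance from $e_i$ is at most
$$\eta:=(3/4)^s\cdot3n^3/p^2.$$
For $L=\operatorname{soft}(M)$, it follows that $\|(I-P)L\|\le\eta\Lambda$. Hence $\|L-PLP\|\le2\eta\Lambda$.

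*Step 2: thresholding in the subspace suffices.* The function
$$\psi(B)=\tfrac12\|B-M\|^2+2\operatorname{tr}|B|$$
is 1-strongly convex on symmetric matrices. Its minimizer is $L$, because $M-L=\operatorname{clip}(M)$ is a subgradient of $2\operatorname{tr}|\cdot|$ at $L$. For the same reason, its minimizer among matrices with $B=PBP$ is
$$L'=U\operatorname{soft}(U^\top MU)\,U^\top.$$
Compression does not increase the trace norm, so
$$\tfrac12\|L'-L\|^2\le\psi(L')-\psi(L)\le\psi(PLP)-\psi(L)\le2\Lambda\|PLP-L\|\le4\eta\Lambda^2.$$
Choose $s$ so that $\|L'-L\|\le\delta/2$. By (3), the matrix $|L'|=U|\operatorname{soft}(U^\top MU)|U^\top$ is then within $\delta/2$ of $|L|$.

*Step 3: the small matrix.* We have
$$\operatorname{soft}(t)=t+\frac{|t-2|-|t+2|}2,\qquad |\operatorname{soft}(t)|=\frac{|t-2|+|t+2|}2-2.$$
After scaling by $\Lambda+2$, it suffices to approximate $|t|$ on $[-1,1]$ to accuracy $\tau=\delta/(2n(\Lambda+2))$ using few multiplications.

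Use the Newton–Schulz iteration $x_0=t$, $x_{k+1}=x_k(3-x_k^2)/2$, which is odd in $t$. For $t\in[0,1]$, the sequence is nondecreasing and stays in $[0,1]$. While $x_k\le1/2$, we have $x_{k+1}\ge\frac{11}8x_k$. Afterwards, $1-x_{k+1}\le\frac34(1-x_k)$.

After $O(\log(1/\tau))$ steps, therefore, $\big|tx_k-|t|\big|\le\tau$ whenever $\tau\le|t|\le1$. The same bound is trivial for $|t|<\tau$. For matrices, each step costs two products of size at most $r\times r$. The additional Frobenius error is at most $\delta/2$. ∎

## 6. The algorithm and proof of Theorem 1

Set
$$J=8h,\qquad \delta=10^{-4}n^{-4},\qquad \theta=\tfrac1{64},\qquad \gamma=1-\tfrac12\sqrt{h/n}.$$

**One round**, given $F$ and $\mu$:

1. Compute $H$, $H^{-1}$ and $N$, using (1) and (2). Set $\tilde M_0=0$.
2. For $j=0,\dots,J$, apply Lemma 9 to $\tilde M_j$ with parameters $r_j$, $\Lambda=9n$ and $\delta$. With its output $\tilde L_j,\tilde Y_j$, define implicitly
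$$\tilde M_{j+1}=\frac{j+1}{j+2}\,(N+R\tilde Y_j).$$
3. Form $\tilde Z=N+R\tilde Y_J-\tilde L_J$, and replace $F$ by $F^+=F(I-\theta\tilde Z)$.

**Main loop.** Start with $\mu=2$ and $F=2^{-1/4}I$. A *stage* consists of $\lceil64\ln(64n^3)\rceil$ rounds. After each stage, if $3n\mu>\varepsilon$, replace $\mu$ by $\gamma^2\mu$ and run another stage. Otherwise, recompute $\Pi$ and $N$ and return
$$X=\sqrt\mu\,F(I-\Pi N)F^\top,\qquad S=\sqrt\mu\,F^{-\top}(I+\Pi^\perp N)F^{-1}.\tag{10}$$

There are $O(\sqrt{n/h}\log(n/\varepsilon))$ stages. Each call to Lemma 9 uses fresh randomness, with $p$ equal to $\varepsilon$ divided by the total number of calls. We show below that the hypotheses of each call hold whenever all earlier calls have succeeded. Thus all calls succeed with probability at least $1-\varepsilon$, and we work on this event.

### 6.1 A round contracts the potential

**Lemma 10.** If $\Phi(F,\mu)\le h$, then $F^+$ is invertible and
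$$\Phi(F^+,\mu)\le(1-\theta)\,\Phi(F,\mu)+\frac{\theta}{64n^2}.$$

*Proof.* We first show by induction that $\|\tilde M_j-M_j\|\le j\delta$, where $M_j$ is the exact sequence (7).

Suppose this holds for some $j\le J$. Then $j\delta\le1/2$. By Lemma 8 and Weyl's inequality, $\|\tilde M_j\|\le9n$, and at most $r_j$ eigenvalues of $\tilde M_j$ lie outside $[-3/2,3/2]$. So Lemma 9 applies. By (3),
$$\big\|\tilde Y_j-|\operatorname{soft}(M_j)|\big\|\le(j+1)\delta,\qquad \|\tilde L_j-\operatorname{soft}(M_j)\|\le(j+1)\delta.$$
The first bound completes the induction.

Lemma 8 gives $\|E_J\|\le1$, so $Z=T(M_J)-\operatorname{soft}(M_J)$ satisfies (4). Also,
$$\xi:=\|\tilde Z-Z\|\le2(J+1)\delta\le\frac1{400n^3}.$$
In particular, $\|\tilde Z\|_{\rm op}\le4$, so $F^+$ is invertible. Using $\|D\|\le2n$ and $\|Z\|^2\ge\frac12\|\tilde Z\|^2-\xi^2$, we obtain
$$\langle\tilde Z,D\rangle\ge\Phi+\tfrac14\|\tilde Z\|^2-3n\xi.\tag{11}$$

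With $B=I-\theta\tilde Z$, the update replaces $\hat S$ by $B\hat SB$ and $\hat X$ by $B^{-1}\hat XB^{-1}$. For $|u|\le1/16$,
$$(1-u)^2\le1-2u+4u^2,\qquad (1-u)^{-2}\le1+2u+4u^2.$$
Apply these inequalities to the eigenvalues of $\theta\tilde Z$, and take inner products with $\hat S\succ0$ and $\hat X\succ0$, respectively. Using $G\succeq0$ and then (11),
$$\begin{aligned}
\Phi(F^+,\mu)-\Phi&\le-2\theta\langle\tilde Z,D\rangle+4\theta^2\langle\tilde Z^2,I+G\rangle\\
&\le-2\theta\langle\tilde Z,D\rangle+4\theta^2\big(\|\tilde Z\|^2+16\Phi\big)\\
&\le(-2\theta+64\theta^2)\Phi+\big(-\tfrac\theta2+4\theta^2\big)\|\tilde Z\|^2+6\theta n\xi\\
&\le-\theta\Phi+\frac\theta{64n^2}.\qquad\blacksquare
\end{aligned}$$

Consequently, a stage that starts with $\Phi\le h$ maintains this bound. After its $t=\lceil64\ln(64n^3)\rceil$ rounds,
$$\Phi\le e^{-\theta t}h+\frac1{64n^2}\le\frac1{32n^2}.\tag{12}$$

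### 6.2 Decreasing $\mu$

**Lemma 11.** If $\Phi(F,\mu)\le1/(32n^2)$, then $\Phi(F,\gamma^2\mu)\le h$.

*Proof.* Use primes for the quantities at $(F,\gamma^2\mu)$. Differences of primal feasible points are orthogonal to differences of dual feasible points, so
$$\langle\hat S-\gamma\hat S',\ \hat X-\gamma\hat X'\rangle=0.$$
Since $\langle\hat S,\hat X\rangle=\langle\hat S',\hat X'\rangle=n$ and $\gamma\ge1/2$,
$$\langle\hat S,\hat X'\rangle+\langle\hat X,\hat S'\rangle=2n+\frac{n(1-\gamma)^2}{\gamma}\le2n+\frac h2.$$

Every eigenvalue $s\le1$ of $\hat S$ or $\hat X$ satisfies $(1-s)^2/2\le\Phi$. Hence $\hat S,\hat X\succeq(1-\frac1{4n})I$, and the left side above is at least $2(1-\frac1{4n})(n+\Phi')$. Therefore
$$\Phi'\le\frac{(1+h)/4}{1-1/(4n)}\le h.\qquad\blacksquare$$

### 6.3 Initialization and output

Initially, $\hat X=X_\mu$, $\hat S=S_\mu/2$, and $\Pi$ projects onto $\operatorname{span}\{A_i\}$. Because the SDP is normalized, $\Pi(I-\hat X)=0$ and $\Pi^\perp I=0$. Thus $N=\Pi^\perp C/2$, so $\|N\|\le1/2$. Lemma 5 with $L=0$ gives
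$$\Phi\le\langle N,D\rangle\le\tfrac12(\Phi+1).$$
Hence $\Phi\le1\le h$. By Lemmas 10 and 11, every stage ends with (12).

At termination, Lemma 4 gives
$$\|N\|\le\|D\|+\|G\|\le2\Phi+\sqrt{2\Phi}<\tfrac12.$$
Thus $I-\Pi N$ and $I+\Pi^\perp N$ have all their eigenvalues in $(1/2,3/2)$. By the definition of $N$,
$$\Pi(I-\Pi N)=\Pi\hat X,\qquad \Pi^\perp(I+\Pi^\perp N)=\Pi^\perp\hat S.$$
These are exactly the scaled primal and dual linear constraints. So the pair (10) is strictly feasible, and $\langle X,S\rangle\le\frac94n\mu\le\varepsilon$.

### 6.4 Running time

Steps 1 and 3 of a round, and the final output, each cost
$$O^*\big(c_H+c_A(n)+m^\omega+n^\omega\big).$$

In step 2, the matrices $\tilde M_j$ are never formed. Given $\tilde Y_j=UBU^\top$, compute
$$y_j=H^{-1}\mathcal A\big((FUB)(FU)^\top\big).$$
This costs $O(c_A(r_j)+\mathrm{MM}(n,r_j)+m^2)$. By (1),
$$\tilde M_{j+1}=\frac{j+1}{j+2}\Big(N+2F^\top\mathcal A^*(y_j)F-UBU^\top\Big).$$
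This representation involves no earlier iterate, so ranks do not accumulate. Since $r_{j+1}\le r_j$, multiplying it by a matrix with $r_{j+1}$ columns costs $O(c_A(r_j)+\mathrm{MM}(n,r_j))$. Lemma 9 needs $O(\log(n/\varepsilon))$ such products.

Split each operation on $r_j$ columns into $\lceil r_j/h\rceil$ operations on at most $h$ columns. By (9), all of step 2 costs
$$O^*\Big(h\,\big(c_A(h)+\mathrm{MM}(n,h)+m^2\big)\Big).$$
There are $O(\sqrt{n/h}\,\log n\,\log(n/\varepsilon))$ rounds. This proves Theorem 1. ∎

## 7. Proofs of Theorem 2 and Proposition 3

**Proof of Theorem 2.** Write $A_i=\sum_{k\in I_i}\sigma_ku_ku_k^\top$, where the sets $I_i$ partition $\{1,\dots,q\}$; pad with zero vectors if necessary. Then $m\le q$. Let $Q=[u_1,\dots,u_q]$. The required operations are as follows.

- The Hessian is $H_{ij}=\sum_{k\in I_i,\,l\in I_j}\sigma_k\sigma_l\,(Q^\top WQ)_{kl}^2$.
- We have $\mathcal A^*(y)U=Q\,\mathrm{Diag}(z)\,Q^\top U$, where $z_k=\sigma_ky_i$ for $k\in I_i$.
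- The entries of $\mathcal A(U_1U_2^\top)$ are signed sums of inner products of corresponding rows of $Q^\top U_1$ and $Q^\top U_2$.

Hence $c_H=O^*(q^\omega)$ and $c_A(r)=O(\mathrm{MM}(q,r))$. For $0\le\kappa\le1/2$, take $h=\lceil q^\kappa\rceil\le n$. Theorem 1 gives time
$$O^*\Big(\sqrt n\,\big(q^{\omega-\kappa/2}+q^{\omega(\kappa)+\kappa/2}\big)\Big).$$
For $\kappa=\min\{\omega-2,\alpha\}\le1/2$, we have $\omega(\kappa)+\kappa/2=2+\kappa/2\le\omega-\kappa/2$. ∎

The numerical exponents in Section 1.2 are obtained as follows.

- With schoolbook multiplication, the same accounting holds with $3$ and $2+\kappa$ in place of $\omega$ and $\omega(\kappa)$. Take $\kappa=1/2$.
- Reference [2] gives $\omega<2.3714$, $\omega(0.35)\le2.001243$ and $\omega(0.40)\le2.009280$. By convexity, $\omega(0.365)<2.0037$. Taking $\kappa=0.365$ gives $e<2.189$.
- If $\omega\le2.25$, taking $\kappa=1/4<\alpha$ gives $e\le2.125$.

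**Proof of Proposition 3.** We use the standard penalty embedding (cf. [5, 11]). Assume $\|C\|=1$, and put
$$a_i=b_i/\rho-\operatorname{tr}A_i,\qquad \beta=(n+4)/\varepsilon.$$
Consider the SDP of order $n+2$ with cost $\bar C=C\oplus0\oplus\beta$ and constraints
$$\langle A_i\oplus0\oplus a_i,\ \bar X\rangle=b_i/\rho,\qquad \operatorname{tr}\bar X=n+2.$$
It is normalized, and its constraints are linearly independent.

The total rank grows by at most $m+n+2$. The new Hessian is obtained from one old Hessian, $O(1)$ applications of $\mathcal A$, and $O^*(m^2+n^\omega)$ further operations. The cost $c_A(r)$ grows by $O(m+nr)$. So the time bounds are unchanged.

Apply Theorem 1 with accuracy $\varepsilon/\|\bar C\|$, which gives an absolute gap of at most $\varepsilon$. If $X^\star$ is optimal for the original SDP and $\operatorname{tr}X^\star\le\rho$, then
$$(X^\star/\rho)\oplus(n+2-\operatorname{tr}X^\star/\rho)\oplus0$$
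is feasible for the new one, with value $\mathrm{OPT}/\rho\le1$.

Let $X'$ be the leading $n\times n$ block of the computed solution, and let $\zeta\ge0$ be its last diagonal entry. Then
$$\langle C,X'\rangle+\beta\zeta\le\mathrm{OPT}/\rho+\varepsilon\le2.$$
Since $\langle C,X'\rangle\ge-(n+2)$, we get $\zeta\le\varepsilon$. The matrix $X=\rho X'\succeq0$ satisfies $\langle C,X\rangle\le\mathrm{OPT}+\varepsilon\rho$ and $\langle A_i,X\rangle-b_i=-\rho a_i\zeta$. These are the required bounds. ∎
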